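\documentclass[12pt]{amsart}
\usepackage{amssymb,stmaryrd}
\usepackage[centering,text={15.5cm,23cm}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
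\newcommand{\cS}{\mathcal{S}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\aj}{aj}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Equidistribution on an anticanonical curve]{Stable sheaves are equidistributed\\ on an anticanonical curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a rational surface with a smooth anticanonical curve $E$. Moduli spaces of stable sheaves on $X$ are Poisson, and their symplectic leaves are cut out by fixing the restriction $V$ of the sheaf to $E$. We lift the scattering diagram of $(\PP^2,E)$ to the elliptic Hall algebra and use it to count the points of all leaves. We treat primitive classes of any positive rank, and of rank zero on $\PP^2$. Once $V$ has the right determinant, the count depends only on discrete invariants of $V$, however special $V$ is. This is an analogue of Takahashi's conjecture for Hodge numbers and in all ranks.

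The answer is symmetric in three parameters, two from $H^1(E)$ and one from the Lefschetz motive. It follows that the Hodge numbers of a single leaf determine the Betti numbers of the whole moduli space. The proper Landau--Ginzburg potential of $\PP^2$ is a specialization of the same polynomials.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Summary}

Curves in a log Calabi--Yau surface are counted according to how they meet the boundary. For the plane with a smooth cubic $E$, these counts are governed by one scattering diagram \cite{CPS,Gr}. Gr\"afnitz, Ruddat and Zaslow \cite{GRZ} studied its broken lines and found that the proper Landau--Ginzburg potential
\begin{equation}\label{eq:W}
W=y+2t^3y^{-2}+5t^6y^{-5}+32t^9y^{-8}+\cdots
\end{equation}
is an open mirror map. See \cite{Y} for higher dimensions.

The diagram records the orders of contact with $E$ and forgets the points of contact. Takahashi \cite{T} predicted that this loses nothing for maximally tangent rational curves: once multiple covers are removed, all possible contact points contribute equally. Bousseau proved this by reading the walls as moduli spaces of sheaves \cite{Bo1,Bo2}. In that reading only the vertical walls carry curves, and the others carry objects of nonzero rank. The contact data of a sheaf $F$ of any rank is its restriction $F|_E$. In this paper we refine the diagram so that it remembers $F|_E$.

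For a moduli space $M$ of stable sheaves and a sheaf $V$ on $E$, put
\[ M(V)=\{F\in M : F|_E\cong V\}. \]
Restriction is always derived. The components of the $M(V)$ are the symplectic leaves of a Poisson structure on $M$ \cite{Bt,Ra1}. We write $\HD(Z;q_1,q_2)$ for the Hodge--Deligne polynomial, normalized so that $\HD(E)=(1-q_1)(1-q_2)$. For the plane, our result has the following special case.

\begin{theorem}\label{thm:P2}
Let $M$ be the moduli space of stable sheaves on $\PP^2_\CC$ of a primitive class of rank $r$ and degree $d$, where $r>0$, or $r=0$ and $d>0$. Put $n=\gcd(r,3d)$. As $V$ runs through the $n^2$ indecomposable sheaves on $E$ of rank $r$ and determinant $\cO_E(d)$, the polynomial $\HD(M(V))$ does not change, and
\[ \sum_j b_{2j}(M)\,t^j=t^{(\dim M-n+1)/2}\,(1+t+\dots+t^{n-1})\,\HD\big(M(V);t,t^{-1}\big). \]
\end{theorem}

When $r=0$ we have $V=\cO_{3dQ}$, and $M(V)$ consists of sheaves on curves that are maximally tangent at $Q$. For some $Q$ all of these curves are integral. When $Q$ is a flex, they include reducible and non-reduced ones. The Hodge--Deligne polynomial does not see the difference.

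The general statement needs some notation. Let $X$ be a smooth projective rational surface over $\CC$ or $\FF_q$, and let $E\subset X$ be a smooth anticanonical curve of genus one. Over $\FF_q$ we assume that all geometric divisor classes are defined over $\FF_q$, and we write $\sigma,\bar\sigma$ for the Frobenius eigenvalues of $E$. Let $H$ be ample and let $\gamma\in K(X)$ be primitive of rank $r$. We assume that one of the following holds:
\begin{itemize}
\item $r>0$ and $H$ is generic, meaning that $\gamma$ is not a sum of two classes of positive rank and nonnegative discriminant with equal reduced Hilbert polynomials;
\item $X=\PP^2$, $r=0$, and the degree is positive.
\end{itemize}
Let $M$ be the moduli space of Gieseker stable sheaves of class $\gamma$.

A sheaf on $E$ is a sum $V=V_1\oplus\dots\oplus V_s$ of semistable sheaves of increasing slope. Let $\mathbf m=(m_1,\dots,m_s)$ list their ranks and degrees. By Atiyah's theorem, each $V_i$ corresponds to a torsion sheaf, that is, to a partition $\lambda(x)$ for each closed point $x\in E$. The \emph{type} of $V$ consists of $\mathbf m$ and, for each $i$, the multiset of pairs $(\deg x,\lambda(x))$. It forgets the points $x$ themselves. Let $\Lambda$ be the ring of symmetric functions in $Y_1,Y_2,\dots$ with its Hall pairing, and let $P_\lambda$ be the Hall--Littlewood functions. Put
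\[ P_{V_i}=\prod_x P_{\lambda(x)}\big(Y^{\deg x};q^{-\deg x}\big),\qquad P_V=P_{V_1}\otimes\dots\otimes P_{V_s}, \]
and $\delta(V)=2-\chi(\gamma,\gamma)-\dim\End V$. Finally, let $q_1q_2q_3=1$, and let $\operatorname{Rep}(SL_3)$ be the ring of integral Laurent polynomials that are symmetric in $q_1,q_2,q_3$.

\begin{theorem}\label{thm:main}
There are elements $\HH_{\gamma,\mathbf m}\in\Lambda^{\otimes s}\otimes\operatorname{Rep}(SL_3)$ such that, for every sheaf $V$ on $E$ of rank $r$ and determinant $\det\gamma|_E$,
\[ |M(V)(\FF_q)|=q^{\delta(V)/2}\,\langle \HH_{\gamma,\mathbf m},P_V\rangle\big|_{(q_1,q_2,q_3)=(\sigma,\bar\sigma,q^{-1})}. \]
Over $\CC$, the same expression with $q=q_1q_2$ equals $\HD(M(V);q_1,q_2)$. The $\HH_{\gamma,\mathbf m}$ are constant in families of $(X,E,H,\gamma)$, and they are computed by finitely many commutators in the elliptic Hall algebra.
\end{theorem}

No genericity is asked of $V$, and $V$ need not be semistable. We write $\HH_\gamma$ for the element with $s=1$.

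\begin{corollary}\label{cor:main}
Over $\CC$, let $V$ have rank $r$ and determinant $\det\gamma|_E$.
\begin{enumerate}
\item \emph{(Equidistribution.)} $\HD(M(V))$ depends only on the type of $V$.
\item \emph{(Triality.)} If $V$ is a direct sum of stable sheaves, then $q_3^{\delta(V)/2}\HD(M(V))$ is a virtual character of $SL_3$.
\item If $V$ is indecomposable and $n=\gcd(r,c_1(\gamma)\cdot E)$, then
\[ \sum_j b_{2j}(M)\,t^j=t^{\delta(V)/2}(1+t+\dots+t^{n-1})\HD\big(M(V);t,t^{-1}\big). \]
\end{enumerate}
\end{corollary}

Parts (1) and (3) contain Theorem~\ref{thm:P2}. Now let $\HH_d$ denote $\HH_\gamma$ for the class on $\PP^2$ of rank zero, degree $d$ and Euler characteristic one.

\begin{corollary}\label{cor:W}
The potential \eqref{eq:W} is
\[ W=y+\sum_{d\ge1}(3d-1)\,\langle\HH_d,p_1p_{3d-1}\rangle\big|_{q_1=q_2=q_3=1}\;t^{3d}y^{1-3d}. \]
\end{corollary}

\subsection*{Steps of the proof and auxiliary results}
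We work over $\FF_q$ and pass to $\CC$ at the end.
\smallskip

\emph{(1) Restriction is multiplicative.} A collection of sheaves on $X$ gives an element of the Hall algebra of $E$ by restriction. This is not a homomorphism of Hall algebras. It does respect products taken in Harder--Narasimhan order (Lemma~\ref{lem:mult}), and wall-crossing needs no more.
\smallskip

\emph{(2) The characters of $E$ decouple.} The Hall algebra of $E$ is a product of commuting factors indexed by characters. An iterated commutator is therefore a sum over these factors. In a primitive class, the sum collapses to a condition on the determinant (Proposition~\ref{prop:decouple}). This is the source of equidistribution.
\smallskip

\emph{(3) Scattering on the plane.} Bridgeland semistable objects restrict into a single tilted heart on $E$ (Lemma~\ref{lem:heart}). So step (1) applies at every joint of the scattering diagram, and each wall function is built from line bundles by commutators (Proposition~\ref{prop:plane}).
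\smallskip

\emph{(4) Blowing up.} This property survives changes of polarization, blow-ups and blow-downs (Lemma~\ref{lem:pol} and Proposition~\ref{prop:blowup}).
\smallskip

\emph{(5) Reading off coefficients.} In a suitable normalization, the relations of the Hall algebra and the initial wall functions involve the parameters only through $\prod_i(1-q_i^k)$. This is the source of triality. The Cauchy identity then gives the formula.

\begin{remark}
The formula in Theorem~\ref{thm:main} has the shape of those of Hausel--Letellier--Rodriguez-Villegas \cite{HLR} and Mellit \cite{Me} for character varieties and parabolic Higgs bundles. In rank zero the leaves are Rains's generalized Hitchin systems \cite{Ra2}. Leaves in positive rank appear in \cite{FO,HP}.

For $r=0$ on $\PP^2$, the factor $1+\dots+t^{3d-1}$ was conjectured in \cite{CGKT}. Bousseau \cite{Bo2} established it and identified the quotient with higher genus log Gromov--Witten invariants. See also \cite{Zh} for recent work on the conjecture of Choi, van Garrel, Katz and Takahashi.
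\end{remark}

\begin{remark}
Several ingredients are borrowed. The structure of the Hall algebra is due to Burban--Schiffmann \cite{BS} and Fratila \cite{Fr}; see also \cite{KSV}. The symmetry of its relations in $q_1,q_2,q_3$ is well known, and our initial wall functions are versions of the series in the five-term relation of Garsia--Mellit \cite{GM}. Step (1) refines an argument of Joyce \cite{J} for numerical invariants of surfaces. The induction in step (3) follows \cite{KS,Bo1}, and step (4) uses the sheaves of Nakajima--Yoshioka \cite{NY}.
\end{remark}

We do not treat non-primitive classes, or rank zero on surfaces other than $\PP^2$. The triality is proved only for polynomials, and the character can be properly virtual (Appendix~\ref{app:rank2}). We expect the following.

\begin{conjecture}
If $V$ is a direct sum of stable sheaves, then the even and odd parts of $\operatorname{gr}^W H^*_c(M(V),\CC)$ carry natural actions of $SL_3$ that induce the character in Corollary~\ref{cor:main}(2).
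\end{conjecture}

\section{The elliptic Hall algebra}

\subsection{The universal algebra}\label{sec:universal}
Put
\[ \kappa_k=(1-q_1^k)(1-q_2^k)(1-q_3^k),\qquad R=\QQ[q_1^{\pm1},q_2^{\pm1}][\kappa_k^{-1}:k\ge1]. \]
Let $|m|$ be the divisibility of $m\in\ZZ^2\setminus0$. The elliptic Hall algebra is generated over $\QQ(q_1,q_2)$ by elements $u_m$, and generators with proportional indices commute. For primitive $m$ and $f\in\Lambda$, let $f[u_m]$ be the image of $f$ under $p_k\mapsto u_{km}$. The remaining relations are
\begin{equation}\label{eq:rel}
[u_n,u_m]=\operatorname{sgn}\det(m,n)\cdot\kappa_{|n|}\cdot h_k[u_{(m+n)/k}],\qquad k=|m+n|,
\end{equation}
whenever $m$ is primitive and the triangle with vertices $0,m,m+n$ has no interior lattice point. Our $u_m$ is $|m|(q^{1/2}-q^{-1/2})$ times the generator of \cite{BS}, where $q=q_1q_2$.

Order the vectors $m$ counterclockwise, starting after any rational ray. By \cite[\S\S5--6]{BS}, the ordered monomials in the $u_m$ form a basis, and their $R$-span $\cE$ is a subalgebra. By \eqref{eq:rel}, permuting $q_1,q_2,q_3$ and fixing all $u_m$ gives automorphisms of $\cE$. We call the fixed elements \emph{symmetric}. They are the elements whose coefficients lie in $R^{S_3}$.

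\subsection{The Hall algebra of $E$}
From here until the end of \S\ref{sec:counts} the ground field is $\FF_q$. Fix an origin $x_0\in E(\FF_q)$. Let $\DD=\mathbf H^+\otimes\mathbf H^-$ be the Drinfeld double of the Hall algebra of $\Coh(E)$, with complex coefficients, as in \cite[\S3]{BS}. It is graded by $K_0(E)$.

By \cite[\S3]{BS}, the spherical twists in $\cO_E$ and $\cO_{x_0}$ generate an action of $SL_2(\ZZ)$ on $\DD$ by algebra automorphisms. The action sends the class of a semistable sheaf to the class of its image, where a sheaf in odd degree is read in $\mathbf H^-$.

By a \emph{heart on $E$} we mean $\Coh(E)$ or one of its tilts $\cC_\mu$ with $\mu\in\QQ$. The objects of $\cC_\mu$ are the sums $V'\oplus V''[1]$ where $V'$ has slopes $>\mu$ and $V''$ has slopes $\le\mu$. Every heart $\cC$ is a translate of $\Coh(E)$ under the action. So each $V\in\cC$ has a class $[V]\in\DD$, and these classes are linearly independent. Put $\br V=|\Aut V|\cdot[V]$. Riedtmann's formula for the product reads
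\begin{equation}\label{eq:prod}
\br A\,\br B=\frac{q^{-\chi(A,B)/2}}{|\Ext^1(A,B)|}\sum_{\epsilon\in\Ext^1(A,B)}\br{V_\epsilon}\qquad(A,B\in\cC),
\end{equation}
where $V_\epsilon$ is the middle term of $\epsilon$. If $V_1,\dots,V_s$ are the semistable summands of $V$ in order of increasing phase, then
\begin{equation}\label{eq:HN}
\br{V_1}\cdots\br{V_s}=q^{-\frac12\sum_{i<j}\dim\Hom(V_i,V_j)}\,\br V .
\end{equation}
In particular, $\br V$ does not depend on the heart containing $V$.

\subsection{Twisted generators}
Let $x$ be a closed point of degree $f$. The torsion sheaves $\cO_{x,\lambda}$ at $x$ span a copy of $\Lambda_\CC$ in an alphabet $X_x$. By \cite[II.1, III.3]{Mac},
\begin{equation}\label{eq:HL}
\br{\cO_{x,\lambda}}=q^{f(|\lambda|+n(\lambda))}\,Q_\lambda(X_x;q^{-f}).
\end{equation}
For a character $\rho$ of $E(\FF_{q^k})$, put
\[ u^\rho_{(0,k)}=(q^{k/2}-q^{-k/2})\sum_{x\in E(\FF_{q^k})}\rho(x)\,p_{k/\deg x}(X_x). \]
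Use $SL_2(\ZZ)$ to define $u^\rho_m$ for all $m$ with $|m|=k$. There is a least $j\mid k$ such that $\rho$ factors through the norm map to $E(\FF_{q^j})$. We call the Frobenius orbit of the resulting character the \emph{core} of $\rho$, and $j$ its degree.

\begin{theorem}[Burban--Schiffmann, Fratila]\label{thm:BSF}\leavevmode
\begin{enumerate}
\item The assignment $u_m\mapsto u_m^{1}$, $(q_1,q_2,q_3)\mapsto(\sigma,\bar\sigma,q^{-1})$ defines a homomorphism $\varphi\colon\cE\to\DD$.
\item If $\rho$ and $\rho'$ have different cores, then $u^\rho_m$ and $u^{\rho'}_{m'}$ commute.
\end{enumerate}
\end{theorem}

Part (1) is in \cite[\S\S5--6]{BS}. Part (2) is \cite[Theorem 5.2]{Fr} when both elements lie in $\mathbf H^+$. The action of $SL_2(\ZZ)$ reduces every other case to this one, unless $m$ and $m'$ point in opposite directions. In that case the two elements move to primitive elements of $\mathbf H^+$ and $\mathbf H^-$, and these commute by the defining relation of the double.

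\begin{lemma}\label{lem:cauchy}
Let $m_1,\dots,m_s$ be primitive classes of a heart $\cC$ with increasing phases, and let $f_i\in\Lambda$ be homogeneous of degree $n_i>0$. Then
\[ \varphi\big(f_1[u_{m_1}]\cdots f_s[u_{m_s}]\big)=\sum_V q^{-\frac12\dim\End V}\prod_i\langle f_i,P_{V_i}\rangle\;\br V, \]
where $V=\bigoplus V_i$ and $V_i\in\cC$ is semistable of class $n_im_i$.
\end{lemma}

\begin{proof}
By \eqref{eq:HN} and the $SL_2(\ZZ)$-action, we may assume $s=1$ and $m_1=(0,1)$. Multiplying the Hall--Littlewood Cauchy identities \cite[III.4]{Mac} over all closed points gives
\[ \exp\sum_{k\ge1}\frac{q^{-k/2}\,u^1_{(0,k)}\,p_k(Y)}{k}=\sum_V P_V(Y)\prod_xQ_{\lambda(x)}(X_x;q^{-\deg x}). \]
Pair this with $f_1(Y)$. Then use \eqref{eq:HL} and $\dim\End\cO_{x,\lambda}=\deg x\cdot(|\lambda|+2n(\lambda))$.
\end{proof}

Let $\int$ be the linear form with $\int\br V=1$ for all $V\in\cC$. By \eqref{eq:prod}, $\int ab=q^{-\det(m,n)/2}\int a\int b$ for $a,b$ of numerical degrees $m,n$. Since $Q_\lambda(t,t^2,\dots;t)=t^{|\lambda|+n(\lambda)}$, formula \eqref{eq:HL} gives $\int p_{k/\deg x}(X_x)=1/(q^k-1)$. Hence
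\begin{equation}\label{eq:int}
\int u_m^\rho=\begin{cases}q^{-|m|/2}(1-\sigma^{|m|})(1-\bar\sigma^{|m|})&\text{if }\rho=1,\\0&\text{otherwise.}\end{cases}
\end{equation}

\section{Definition of invariants and tropical elements}

For $\gamma\in K(X)$, let $\bar\gamma=(r,c_1\cdot E)\in\ZZ^2$. Serre duality gives
\begin{equation}\label{eq:euler}
\chi(\alpha,\beta)-\chi(\beta,\alpha)=\chi(\alpha|_E,\beta|_E)=\det(\bar\alpha,\bar\beta).
\end{equation}

\begin{definition}
Let $\cS$ be a set of isomorphism classes in $D^b(X)$. Assume that it has finitely many members in each class, and that all of them restrict into one heart on $E$. With central variables $z^\gamma$, put
\[ \Res(\cS)=\sum_{F\in\cS}\frac{q^{\chi(F,F)/2}}{|\Aut F|}\,\br{F|_E}\,z^{[F]}. \]
\end{definition}

\begin{lemma}\label{lem:mult}
Let $\cS'$ and $\cS''$ be such sets. Assume that they lie in the heart of one $t$-structure on $D^b(X)$, that they restrict into the same heart on $E$, and that $\Hom(B,A)=0$ for all $A\in\cS'$ and $B\in\cS''$. Let $\cS$ be the set of middle terms of all extensions $0\to B\to F\to A\to0$. If each class arises from finitely many pairs $(A,B)$, then
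\[ \Res(\cS)=\Res(\cS')\Res(\cS''). \]
\end{lemma}

\begin{proof}
In the exact sequence
\[ \Hom(B|_E,A|_E[j-1])\to\Hom(B,A\otimes K_X[j])\to\Hom(B,A[j]), \]
both outer terms vanish for $j\le0$. By Serre duality, $\Ext^{j}(A,B)=0$ for $j\ge2$. Thus $|\Ext^1(A,B)|/|\Hom(A,B)|=q^{-\chi(A,B)}$. Moreover $\Ext^2(A,B\otimes K_X)=\Hom(B,A)^*=0$, so the restriction map
\[ \Ext^1(A,B)\to\Ext^1(A|_E,B|_E) \]
is surjective. Averaging $\br{F|_E}$ over extensions on $X$ therefore gives the average that appears in \eqref{eq:prod}.

The subobject $B$ is determined by $F$, because $\Hom(\cS'',\cS')=0$. So the pair $(A,B)$ contributes
\[ \frac{q^{\frac12\chi(F,F)-\chi(A,B)+\frac12\chi(A|_E,B|_E)}}{|\Aut A|\,|\Aut B|}\;\br{A|_E}\,\br{B|_E}\,z^{[A]+[B]} \]
to $\Res(\cS)$. By \eqref{eq:euler}, the exponent equals $\frac12\chi(A,A)+\frac12\chi(B,B)$.
\end{proof}

Let $\aj\colon K_0(E)\to E(\FF_q)$ be the homomorphism that kills $[\cO_E]$ and sends $[\cO_x]$ to $x$ for each rational point $x$. It is $SL_2(\ZZ)$-invariant, because the two twists change classes by multiples of $[\cO_E]$ and $[\cO_{x_0}]$.

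Let $\alpha\in K(X)$ be a class with $\bar\alpha$ primitive. Then $\alpha|_E$ is the class of a stable object $S$, which is unique up to even shift. It is a translate of $\cO_x$, where $x=\aj(\alpha|_E)$. Define $\lambda_k(\alpha)\in\DD$ by
\[ \Psi_\alpha=\sum_{k\ge0}q^{k^2/2}\,[S^{\oplus k}]\,z^{k\alpha}=\exp\sum_{k\ge1}\lambda_k(\alpha)\,z^{k\alpha}. \]
If $F$ is an exceptional object with $F|_E\cong S$, then $\Psi_{[F]}=\Res\{F^{\oplus k}:k\ge0\}$.

We have $q^{k^2/2}[\cO_x^{\oplus k}]=q^{k/2}e_k(X_x)$. So $\lambda_k(\alpha)$ is a translate of $(-1)^{k-1}q^{k/2}p_k(X_x)/k$. Since $\varphi(\kappa_k)=(1-q^{-k})|E(\FF_{q^k})|$, Fourier inversion on $E(\FF_{q^k})$ gives
\begin{equation}\label{eq:lambda}
\lambda_k(\alpha)=\frac{(-1)^{k-1}}{k\,\varphi(\kappa_k)}\sum_\rho\rho(x)^{-1}\,u^\rho_{k\bar\alpha}.
\end{equation}

\begin{definition}
An element $\ell\in\DD$ is \emph{tropical of class $\gamma$} if it is a $\QQ$-linear combination of iterated commutators of elements $\lambda_{k_j}(\alpha_j)$ with $\sum_jk_j\alpha_j=\gamma$. The classes $\alpha_j$ are allowed to live on a blow-up of $X$ in a rational point of $E$. Given such an expression, the \emph{lift} $\tilde\ell\in\cE$ is obtained by substituting
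\[ \lambda_k(\alpha)\longmapsto\frac{(-1)^{k-1}}{k\,\kappa_k}\,u_{k\bar\alpha}. \]
\end{definition}

Every lift is symmetric. Let $\pr_\gamma$ be the projection of $\DD$ onto its graded piece of degree $\gamma|_E\in K_0(E)$.

\begin{proposition}\label{prop:decouple}
If $\ell$ is tropical of primitive class $\gamma$, then $\ell=|E(\FF_q)|\cdot\pr_\gamma\varphi(\tilde\ell)$.
\end{proposition}

\begin{proof}
We may assume that $\ell$ is a single iterated commutator. Split each entry \eqref{eq:lambda} according to cores. By Theorem~\ref{thm:BSF}(2), only the terms in which all entries have the same core survive. The degree of that core divides every $k_j$. As $\gamma$ is primitive, the core has degree one, so it is a character $\eta$ of $E(\FF_q)$.

Let $\tau_\eta$ be the automorphism of $\DD$ that multiplies the piece of degree $c$ by $\eta(\aj c)$. If $\rho$ is the pullback of $\eta$ under the norm, then $u_m^\rho=\tau_\eta(u^1_m)$, and $\rho(x)=\eta(kx)$ for rational $x$. Therefore
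\[ \ell=\sum_\eta\eta\big(\aj(\gamma|_E)\big)^{-1}\,\tau_\eta\varphi(\tilde\ell). \]
Orthogonality of characters finishes the proof.
\end{proof}

\section{The scattering diagram of the plane}\label{sec:plane}

The discriminant of a class is $\Delta=c_1^2-2r\ch_2=r^2-\chi(\gamma,\gamma)$. Bogomolov's inequality $\Delta\ge0$ holds on our surfaces in every characteristic. Indeed, a geometrically slope stable sheaf has $\Ext^2(F,F)=0$, so $\chi(F,F)\le1$. The semistable case follows from the Hodge index theorem.

\subsection{Stability conditions}
Let $X=\PP^2$ and write $\ch(\gamma)=(r,d,e)$. For $p=(x,y)$ with $2y+x^2>0$, put
\[ d^x=d-rx,\qquad e^x=e-dx+\tfrac12rx^2,\qquad \nu_p=\frac{e-dx-ry}{d-rx}=\frac{e^x-\frac12(2y+x^2)\,r}{d^x}. \]
Then $\nu_p$ is a slope function on the tilt $\cA_x$ of $\Coh(\PP^2)$. For an object of $\cA_x$, the sheaf $H^{-1}$ is torsion free with slopes $\le x$, and the torsion free quotients of $H^0$ have slopes $>x$.

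Let $\cP_p$ be the category of $\nu_p$-semistable objects of slope zero. Let $L_\gamma$ be the ray on which $\nu_p(\gamma)=0$ and $d^x>0$, oriented by the vector $(-r,d)$. If $\Delta(\gamma)\ge0$, it starts on the parabola $2y+x^2=0$. A \emph{decomposition of $\gamma$ at $p$} is an expression $\gamma=\sum\gamma_i$ with $p\in L_{\gamma_i}$ and $\Delta(\gamma_i)\ge0$. We call $p$ a \emph{joint of $\gamma$} if there is a decomposition whose terms are not all proportional. Joints are rational points.

We use the following standard facts \cite{Br,MS,Bo1}. Their proofs use the ground field only through Bogomolov's inequality; see also \cite{BLM} for general base fields.
\begin{itemize}
\item[(B1)] $\cP_p$ is abelian of finite length and closed under extensions, and its objects have $\Delta\ge0$. A class has finitely many decompositions at $p$. If the terms of one are not all proportional, then $\Delta(\gamma_i)<\Delta(\gamma)$ for all $i$.
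\item[(B2)] $\cO(n)$ is stable for $x<n$, and $\cO(n)[1]$ is stable for $x>n$.
\item[(B3)] For $p'\in L_\gamma$ near $p\in L_\gamma$, the objects of class $\gamma$ in $\cP_{p'}$ are those objects of $\cP_p$ that have no subobject in $\cP_p$ with $\nu_{p'}>0$.
\item[(B4)] Only finitely many joints of $\gamma$ lie beyond any given point of $L_\gamma$. If $r\ge0$, then beyond the last joint the objects of class $\gamma$ in $\cP_p$ are the Gieseker semistable sheaves.
\end{itemize}

\begin{lemma}\label{lem:heart}
If $p$ is rational and $F\in\cP_p$, then $F|_E\in\cC_{3x}$.
\end{lemma}

\begin{proof}
We begin with two estimates. Let $N$ be torsion free, with all slopes in $[x-3,x]$ or all slopes in $[x,x+3]$. Bogomolov's inequality for its Harder--Narasimhan factors gives
\begin{equation}\label{eq:bog}
e^x(N)\le\tfrac12\sum_j r_j(\mu_j-x)^2\le\tfrac32\,|d^x(N)|.
\end{equation}
A sheaf $U$ on $E$ of rank $s$, viewed on $\PP^2$, has $d^x(U)=3s$ and $e^x(U)=\deg U-3xs-\frac92s$.

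Since $H^{-1}(F)$ is torsion free, $F|_E$ has cohomology only in degrees $-1$ and $0$. By adjunction, it suffices to prove the following two claims for a semistable sheaf $U$ on $E$.

\emph{If $\mu(U)\le3x$, then $\Hom(F,U)=0$.} Otherwise let $G$ be the image in $\cA_x$ of a nonzero map. It is a sheaf and fits into a sequence $0\to N\to G\to U'\to0$. Here $U'\subset U$ has some rank $s>0$, and $N$ is torsion free with slopes $\le x$. The equation of $E$ gives a map $G(-3)\to N$ with torsion cokernel, so the slopes of $N$ exceed $x-3$. By \eqref{eq:bog},
\[ e^x(G)\le\tfrac32\big(3s-d^x(G)\big)-\tfrac92s=-\tfrac32\,d^x(G)<0. \]
Thus $\nu_p(G)<0$, which is impossible for a quotient of $F$.

\emph{If $\mu(U)>3x$, then $\Hom(U(3),F)=0$.} Otherwise let $Q$ be the image and $G$ the kernel in $\cA_x$ of a nonzero map. Then $G$ is a sheaf, and its torsion injects into $U(3)$. Dividing both by this torsion, we may assume that $G$ is torsion free. The new $U$ is a quotient of the old one, so its rank $s$ still satisfies $\deg U\ge3xs$. Now $G(-3)$ embeds in $H^{-1}(Q)$, so the slopes of $G$ lie in $(x,x+3]$. By \eqref{eq:bog},
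\[ e^x(Q)\ge\tfrac92s-\tfrac32\,d^x(G)=\tfrac32\,d^x(Q). \]
As $Q\subset F$, we have $d^x(Q)>0$. Also $Q$ has rank $\le0$. Thus $\nu_p(Q)>0$, which is impossible for a subobject of $F$.
\end{proof}

\begin{lemma}\label{lem:initial}
Suppose that $|x-n|<1$ and that $y<\frac12m^2-mx$ for $m=n\pm1$. Then every object of $\cP_p$ is a sum of copies of $\cO(n)$ or of $\cO(n)[1]$.
\end{lemma}

\begin{proof}
Let $F\in\cP_p$ and $m\in\{n+1,n+2\}$. The hypotheses give $\nu_p(\cO(m))>0>\nu_p(\cO(m-3)[1])$. By (B2), $\Hom(\cO(m),F[j])=0$ for $j\le0$. For $j\ge1$ this group is dual to $\Hom(F,\cO(m-3)[2-j])$, which vanishes as well. By Beilinson's theorem, $F$ lies in the subcategory generated by $\cO(n)$.
\end{proof}

The regions in Lemma~\ref{lem:initial} cover a neighbourhood of the parabola.

\subsection{Wall functions}
Let $p\in L_\gamma$ be a rational point that is not a joint of $\gamma$. Define $\ell_p(\gamma)$ to be the coefficient of $z^\gamma$ in $\log\Res(\cP_p)$. It involves only the objects of classes $c\gamma$ with $0<c\le1$.

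\begin{proposition}\label{prop:plane}
These objects are finite in number, and $\ell_p(\gamma)$ is tropical of class $\gamma$. The expression for it does not depend on $q$ or $E$.
\end{proposition}

\begin{proof}
We use induction on $\Delta(\gamma)\ge0$. Near the start of $L_\gamma$, Lemma~\ref{lem:initial} shows that $\ell_p(\gamma)=\lambda_k(\pm[\cO(n)])$ if $\gamma=\pm k[\cO(n)]$, and that $\ell_p(\gamma)=0$ otherwise. By (B3) nothing changes between joints. By (B4) it remains to cross a single joint $p$.

Put $s=r/d^x$. Move from $p$ in the direction $\varepsilon(-r,d)$. For a class $\gamma'$ with $p\in L_{\gamma'}$, the numerator of $\nu(\gamma')$ becomes $\varepsilon(rd'-r'd)$. This has the sign of $\varepsilon\,(s(\gamma)-s(\gamma'))$. By (B3), the objects just before $p$ are therefore the $s$-semistable objects of $\cP_p$, and those just after $p$ are the $(-s)$-semistable ones.

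Every object of $\cP_p$ has a Harder--Narasimhan filtration for each of the slopes $\pm s$. The filtration for $s$ proves finiteness, by (B1) and induction. By Lemma~\ref{lem:heart}, we can apply Lemma~\ref{lem:mult} to both filtrations. This gives
\begin{equation}\label{eq:joint}
\prod_{c\ \text{increasing}}\exp\sum_{s(\gamma')=c}\ell^{\rm in}(\gamma')z^{\gamma'}
=\Res(\cP_p)=
\prod_{c\ \text{decreasing}}\exp\sum_{s(\gamma')=c}\ell^{\rm out}(\gamma')z^{\gamma'},
\end{equation}
where $\ell^{\rm in}(\gamma')$ and $\ell^{\rm out}(\gamma')$ are the values on $L_{\gamma'}$ just before and just after $p$.

By the Baker--Campbell--Hausdorff formula, $\ell^{\rm out}(\gamma)-\ell^{\rm in}(\gamma)$ is a rational Lie polynomial in the $\ell^{\rm in}(\gamma_i)$. The $\gamma_i$ come from decompositions whose terms are not all proportional. They have smaller discriminant by (B1), so the induction hypothesis applies. Only numerical data were used.
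\end{proof}

\begin{remark}
In other words, we have a scattering diagram with values in $\cE$. Its initial rays are tangent to the parabola at the points with $x=n\in\ZZ$, and they carry the functions
\[ \exp\sum_{k\ge1}\frac{(-1)^{k-1}}{k\,\kappa_k}\,u_{\pm k(1,3n)}\,z^{\pm k[\cO(n)]}. \]
Equation \eqref{eq:joint} says that the diagram is consistent. The substitution \eqref{eq:int} turns the initial functions into quantum dilogarithms. This recovers the diagram of \cite{Bo1}, which is the $\boldsymbol q$-refined diagram of \cite{GRZ} up to unfolding and normalization.
\end{remark}

\section{Relating the invariants under a blow-up}\label{sec:blowup}

In this section $H$ is ample, or the pullback of an ample class under a blow-up. Torsion free sheaves restrict into $\Coh(E)$. For each slope, take $\Res$ of the set consisting of $0$ and the torsion free $\mu_H$-semistable sheaves of that slope. Let $\ell_H(\gamma)$ be the coefficient of $z^\gamma$ in its logarithm. This is a finite sum by boundedness, Bogomolov's inequality and the Hodge index theorem. Define $\ell^G_H(\gamma)$ in the same way from Gieseker semistable sheaves with a fixed reduced Hilbert polynomial.

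We call $(X,H)$ \emph{tropical} if $\ell_H(\gamma)$ is tropical of class $\gamma$ for all $\gamma$ of positive rank.

\begin{lemma}\label{lem:pol}
This property does not depend on $H$. For ample $H$, it holds if and only if all $\ell_H^G(\gamma)$ of positive rank are tropical.
\end{lemma}

\begin{proof}
The Gieseker Harder--Narasimhan factors of a slope semistable sheaf are slope semistable of the same slope. By Lemma~\ref{lem:mult} and the Baker--Campbell--Hausdorff formula, $\ell_H(\gamma)-\ell^G_H(\gamma)$ is a Lie polynomial in elements $\ell^G_H(\gamma_i)$ of smaller rank. The second claim follows by induction on the rank.

The walls for a class $\gamma$ are locally finite in the positive cone, so a segment of polarizations has finitely many critical points; see \cite[\S4.C]{HL} and \cite[\S5]{J}. Let $H_0$ be a point of the segment, and let $H'$ be close to it. Then $\mu_{H'}$-semistable sheaves of class $\gamma$ are $\mu_{H_0}$-semistable. Also, the $\mu_{H'}$-factors of a $\mu_{H_0}$-semistable sheaf of class $\gamma$ are $\mu_{H_0}$-semistable of the same slope. The same argument now compares $\ell_{H_0}$ with $\ell_{H'}$.
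\end{proof}

Let $\pi\colon\widehat X\to X$ be the blow-up of a point $P\in E(\FF_q)$, with exceptional curve $C$. We identify $E$ with its strict transform.

\begin{proposition}\label{prop:blowup}
For ample $H$, the pair $(X,H)$ is tropical if and only if $(\widehat X,\pi^*H)$ is.
\end{proposition}

\begin{proof}
Fix a slope $\mu$. We consider only sheaves $F$ on $\widehat X$ that, away from $C$, are zero or agree with a torsion free $\mu_H$-semistable sheaf of slope $\mu$. Following \cite{NY}, put
\begin{align*}
\cM_m&=\{F:\Hom(F,\cO_C(m-1))=0=\Hom(\cO_C(m),F)\},\\
\cN_m&=\{F:\Hom(F,\cO_C(m-1))=0=\Hom(\cO_C(m+1),F)\}.
\end{align*}
These sheaves have no zero-dimensional subsheaves, so they restrict into $\Coh(E)$. Write $c_j=[\cO_C(j)]$. For $\gamma$ of rank $r$, put
\[ a_m(\gamma)=c_1(\gamma)\cdot C-rm,\qquad D_m(\gamma)=\Delta\big(\pi_*(\gamma(mC))\big). \]
Riemann--Roch gives
\begin{align}
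D_{m+1}(\gamma-kc_m)&=D_m(\gamma)-2r\,a_m(\gamma),\label{eq:D}\\
\Delta(\gamma-c_{j_1}-\dots-c_{j_k})&=\Delta(\gamma)+\textstyle\sum_i\big(r-2a_{j_i}(\gamma)\big)-k^2.\label{eq:Delta}
\end{align}

\emph{i) Comparison with $X$.} Let $F\in\cM_0$. Then $F|_C$ has no quotient of negative degree, so $R^1\pi_*F=0$. Also $\Hom(\cO_P,\pi_*F)=\Hom(\cO_C,F)=0$. Hence $\pi_*F$ is torsion free and semistable, and $D_0(F)\ge0$.

By Serre duality, $\Ext^2(F,\cO_C(-1))=0$. So $a_0(F)=\dim\Ext^1(F,\cO_C(-1))\ge0$. In particular, the only member of $\cM_0$ of rank zero is $0$. If $a_0(F)=0$, then $R\Hom(F,\cO_C(-1))=0$, and $F$ is the derived pullback of $\pi_*F$. Conversely, the derived pullback of a torsion free semistable sheaf lies in $\cM_0$. Pullback preserves automorphisms and restrictions to $E$.

Tensoring with $\cO(-mC)$ gives the corresponding statements for $\cM_m$. This twist acts on $\DD$ by an automorphism that permutes the elements $\lambda_k(\alpha)$.

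\emph{ii) Wall-crossing.} Let $F\in\cN_m$. The image of the evaluation map $\Hom(\cO_C(m),F)\otimes\cO_C(m)\to F$ receives no map from $\cO_C(m+1)$. So it is a sum of copies of $\cO_C(m)$, and the evaluation map is injective. Its cokernel lies in $\cM_m$, because $\cO_C(m)$ is rigid. Dually, $F\to\Hom(F,\cO_C(m))^*\otimes\cO_C(m)$ is surjective with kernel in $\cM_{m+1}$. Conversely, all extensions of either kind lie in $\cN_m$.

By \eqref{eq:D}, a class of positive rank that occurs in $\cM_m$ therefore satisfies $0\le2r\,a_m\le D_m$. So for given $\gamma$, only finitely many classes $\gamma-kc_m$ occur in $\cM_{m+1}$. Induction on $D_m$ now shows that $\cM_m$ and $\cN_m$ are finite in each class. Lemma~\ref{lem:mult} gives
\[ \Res(\cM_m)\,\Psi_{c_m}=\Res(\cN_m)=\Psi_{c_m}\Res(\cM_{m+1}). \]
Let $\ell_m(\gamma)$ be the coefficients of $\log\Res(\cM_m)$. They are finite sums, since $\gamma$ is determined by $\pi_*(\gamma(mC))$ and $a_m(\gamma)\ge0$. They vanish unless $\gamma$ occurs in $\cM_m$, since $\cM_m$ is closed under direct sums. Conjugation by $\Psi_{c_m}$ yields the finite sum
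\begin{equation}\label{eq:rec}
\ell_m(\gamma)=\ell_{m+1}(\gamma)+\sum_{k\ge1}\big(\text{iterated commutators of the $\lambda_j(c_m)$ with }\ell_{m+1}(\gamma-kc_m)\big).
\end{equation}
If $a_m(\gamma)=0$, then $\ell_m(\gamma)$ is a twist of some $\ell_H(\gamma_0)$ by i). If $a_m(\gamma)>0$, then every term on the right of \eqref{eq:rec} has smaller $D$. So all $\ell_m(\gamma)$ are tropical if $(X,H)$ is.

\emph{iii) The limit $m\to-\infty$.} Fix $\gamma$ with $r>0$. Suppose that a torsion free semistable sheaf of class $\gamma$ surjects onto $\cO_C(j)$. Bogomolov's inequality for the kernel, together with \eqref{eq:Delta}, bounds $j$ from below. So all such sheaves lie in $\cM_m$ for $m\ll0$.

Conversely, the torsion of a sheaf in $\cM_m$ is filtered by sheaves $\cO_C(j)$ with $j<m$. If the torsion is nonzero and $m\ll0$, then by \eqref{eq:Delta} the torsion free quotient violates Bogomolov's inequality. So the two sets of sheaves of class $\gamma$ agree. Both conditions pass to direct sums and summands. Hence $\ell_m(\gamma)=\ell_{\pi^*H}(\gamma)$ for $m\ll0$, which proves one implication.

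\emph{iv) The converse.} A term of \eqref{eq:rec} with $k\ge1$ requires $a_{m+1}(\gamma-kc_m)\ge0$, that is, $k\ge r-a_m(\gamma)$. If $a_m(\gamma)>0$, then \eqref{eq:Delta} shows that this term has smaller discriminant. Iterating \eqref{eq:rec}, we find that $\ell_{\pi^*H}(\pi^*\gamma_0)-\ell_H(\gamma_0)$ is a sum of commutators of the $\lambda_j(c_m)$ with twists of elements $\ell_H(\gamma_0')$, where $\Delta(\gamma_0')<\Delta(\gamma_0)$. Induction on $\Delta$ finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Point counts}\label{sec:counts}
Every $(-1)$-curve on $X$ meets $E$ once. Contracting such curves leads to $\PP^2$, to $\PP^1\times\PP^1$ or to the second Hirzebruch surface. So either $X$, or its blow-up in one rational point of $E$, is obtained from $\PP^2$ by successively blowing up rational points of the cubic.

By Proposition~\ref{prop:plane}, (B4) and Lemma~\ref{lem:pol}, the plane is tropical. By \S\ref{sec:blowup}, so is $(X,H)$. Thus $\ell=\ell^G_H(\gamma)$ is tropical when $r>0$. When $r=0$, let $\ell=\ell_p(\gamma)$ for $p$ beyond the last joint.

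In both cases the logarithm has a single term in degree $\gamma$, and every sheaf has automorphism group $\FF_q^*$. Hence
\[ \ell=\frac{q^{\chi(\gamma,\gamma)/2}}{q-1}\sum_{F\in M(\FF_q)}\br{F|_E}. \]
Proposition~\ref{prop:decouple} now gives
\begin{equation}\label{eq:master}
\sum_{F\in M(\FF_q)}\br{F|_E}=q^{1-\chi(\gamma,\gamma)/2}\,\pr_\gamma\varphi(\kappa_1\tilde\ell).
\end{equation}

All $F|_E$ lie in one heart $\cC$, namely $\Coh(E)$ if $r>0$ and $\cC_{3x}$ if $r=0$. Expand $\kappa_1\tilde\ell$ in ordered monomials, listing the half-plane of $\cC$ first. The algebra $\DD$ is the tensor product of the subalgebras attached to $\cC$ and $\cC[1]$, and the left side of \eqref{eq:master} lies in the first factor. So we may drop all monomials that leave the half-plane.

Collect the remaining monomials into products $f_1[u_{m_1}]\cdots f_s[u_{m_s}]$. This defines elements $\HH_{\gamma,\mathbf m}\in\Lambda^{\otimes s}\otimes R$. Their coefficients are $S_3$-invariant, because $\kappa_1\tilde\ell$ is symmetric. By Lemma~\ref{lem:cauchy}, the coefficient of $\br V$ in \eqref{eq:master} gives the formula of the theorem. It holds for every $V\in\cC$ of class $\gamma|_E$.

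\subsection{Polynomiality}
The expression for $\ell$ depends only on $\gamma$, on the sequence of blow-ups and on the polarizations used along the way. The pairs $(X,E)$ built by this sequence form an irreducible family over $\ZZ$, and ampleness is an open condition. So the same $\HH_{\gamma,\mathbf m}$ serve for some member over a finite field with $E$ ordinary, and over all finite extensions of that field. For this member, $\sigma$ and $\bar\sigma$ are multiplicatively independent.

Choose partitions $\mu^i$ of $|m_i|$. After extending the field, we can find $V$ with the right determinant such that each $V_i$ is a sum of distinct geometrically stable objects with multiplicities $\mu^i$. Indeed, the determinant imposes one equation $\sum\mu^i_jx^i_j=\text{const}$ on points of $E$, and its solutions do not all lie on diagonals. For such $V$ we have $P_V=e_{\mu^1}\otimes\dots\otimes e_{\mu^s}$.

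Write $\langle\HH_{\gamma,\mathbf m},P_V\rangle=N/D$ with Laurent polynomials $N$ and $D$. The zeta function of the constructible set $M(V)$ is rational. So there are $n_j\in\ZZ$ and $\omega_j\in\CC^*$ with
\[ N(\sigma^k,\bar\sigma^k)=D(\sigma^k,\bar\sigma^k)\sum_jn_j\omega_j^k\qquad\text{for all }k\ge1. \]
This is an identity in the group ring $\QQ[\CC^*]$. Projecting it to the subgroup $\langle\sigma,\bar\sigma\rangle\cong\ZZ^2$ shows that $N/D\in\ZZ[q_1^{\pm1},q_2^{\pm1}]$. The $e_\mu$ form a $\ZZ$-basis of $\Lambda$, so $\HH_{\gamma,\mathbf m}\in\Lambda^{\otimes s}\otimes\operatorname{Rep}(SL_3)$. The argument also shows that the point counts determine $\HH_{\gamma,\mathbf m}$, so it is independent of our choices.

\subsection{Complex coefficients}
Modulo two, both $\chi(\gamma,\gamma)$ and $|\bar\gamma|$ are quadratic refinements of the form \eqref{eq:euler}. They agree on line bundles, hence everywhere. Likewise $\dim\End V\equiv|\bar\gamma|$. So $\delta(V)$ is even, and the point count is a polynomial in $q^{\pm1}$ and $|E(\FF_q)|$.

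Given $(X,E,H,V)$ over $\CC$, spread it out over a finitely generated ring, keeping the type of $V$ constant. The formula then holds over every finite field to which this ring maps. By Katz's theorem \cite{Ka}, classes in the Grothendieck ring of complex varieties with equal point counts on a spreading out have equal Hodge--Deligne polynomials. Replacing $q$ by $q_1q_2$ and $|E(\FF_q)|$ by $(1-q_1)(1-q_2)$ completes the proof of Theorem~\ref{thm:main}.\qed

\subsection{Proof of Corollary~\ref{cor:main}}
Part (1) is immediate. For (2), note that $P_{(1^k)}=e_k$ does not involve $q$.

For (3), apply $\int$ to \eqref{eq:master}, keeping only the monomials in the half-plane of $\cC$. Write $\pr_\gamma$ as an average over the twists $\tau_\eta$. By \eqref{eq:int}, only $\eta=1$ contributes. A monomial $u_{m_1}\cdots u_{m_j}$ contributes its coefficient, times an integral power of $q$, times
\[ \frac{\prod_{i=1}^j(1-q_1^{|m_i|})(1-q_2^{|m_i|})}{(1-q_1)(1-q_2)}. \]
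The total is a Laurent polynomial, and it equals $\HD(M)$ by Katz's theorem.

Now set $q_1=1$ and $q_2=t$. The coefficients have no poles, so all monomials with $j\ge2$ drop out. The coefficient of $u_{\bar\gamma}$ is $\langle\HH_\gamma,p_n\rangle/n$. The variety $M$ is smooth and projective with algebraic cohomology \cite{Mar}. Hence
\[ \sum_jb_{2j}(M)\,t^j=t^{(2-\chi(\gamma,\gamma)-n)/2}\,\frac{1-t^n}{1-t}\,\langle\HH_\gamma,p_n\rangle\big|_{(1,t,t^{-1})}. \]
An indecomposable $V$ has $\dim\End V=n$ and $P_V=P_{(n)}$, which equals $p_n$ at $q=1$. So $\HD(M(V);t,t^{-1})=\langle\HH_\gamma,p_n\rangle|_{(t,t^{-1},1)}$. The two evaluations agree by symmetry.\qed

\subsection{Proof of Corollary~\ref{cor:W}}
Put $n=3d-1$. By steps (1)--(3) in the introduction of \cite{GRZ}, the coefficient of $t^{3d}y^{-n}$ in $W$ is $R_{1,n}/n$. Here $R_{1,n}$ counts genus zero log maps of degree $d$ that meet $E$ transversally at a given very general point $P$ and with order $n$ at a second point $Q$. There are $n^2$ possible points $Q$. For $V=\cO_P\oplus\cO_{nQ}$, Theorem~\ref{thm:main} says that the Euler characteristic $e(M(V))$ is the value of $\langle\HH_d,p_1p_n\rangle$ at $q_i=1$. It remains to show that $Q$ contributes $e(M(V))$ to $R_{1,n}$.

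The point $Q$ is not torsion with respect to a flex, so every curve $B$ that cuts out $P+nQ$ is integral. The log maps are therefore the normalizations of those $B$ that are rational and unibranch at $Q$. The log normal sheaf of such a map has degree zero. Since $P$ is general, it has a section that does not vanish at $P$, so it is trivial. Thus the map is an immersion away from $Q$ and counts with multiplicity one.

The sheaves in $M(V)$ supported on $B$ form the open part of its compactified Jacobian where the sheaf is locally free at $Q$. We argue as in \cite[\S\S2--3]{Be}. A line bundle on $B$ fixes a sheaf $F$ exactly when it becomes trivial on $\operatorname{Spec}\mathcal{E}nd(F)$. So this open part has Euler characteristic zero unless $B$ is rational and unibranch at $Q$. In that case only the sheaves coming from the minimal unibranch partial normalization contribute. That curve is smooth away from $Q$, so these sheaves form an affine space and contribute one.\qed

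\appendix

\section{Explicit point counting}

Put $\xi=q_1^{-1}+q_2^{-1}+q_3^{-1}$. The first instance of triality is
\[ |(\PP^2\setminus E)(\FF_q)|=q^2+\sigma+\bar\sigma=q\,\xi. \]

\subsection{Degrees $1$, $2$ and $3$}
For $d\le2$, the space $M$ is the linear system of curves, and every divisor in $|\cO_E(d)|$ lies on exactly one of them. So $\HH_1=h_3$ and $\HH_2=h_6$.

For $d=3$, the space $M$ is the universal cubic $\{(B,x):x\in B\}$. The sheaf fails to be locally free only when $x$ is a singular point of $B$. The cubics that cut out a given divisor on $E$ form an affine line, and each point off $E$ lies on exactly one of them. So nine distinct rational points give $q\xi+9q$ sheaves. The type $\cO_P^{\oplus2}$ plus seven further points gives one sheaf, and the other polystable types give none. Hence
\[ \HH_3=\xi\,h_9+h_8h_1. \]
Corollary~\ref{cor:W} gives the coefficients $2\cdot1$, $5\cdot1$ and $8\cdot(3+1)=32$, in agreement with \eqref{eq:W}.

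For $V=\cO_{9Q}$, the theorem predicts $q\langle\HH_3,P_{(9)}\rangle=q\xi+q-1$ points. Indeed, exactly one cubic of the affine line is singular at $Q$. It is irreducible if $Q$ is not a flex, and it is the triple tangent line if $Q$ is a flex.

\subsection{A rank two example}\label{app:rank2}
Let $X$ be the plane blown up in one point, with line class $L$ and exceptional curve $C$. Take $H=3L-2C$, $r=2$, $c_1=D=3L-4C$ and $c_2=0$. Then $M=\PP^4$ is the space of nonsplit extensions of $\cO(D)$ by $\cO$. Restriction identifies it with the space of such extensions on $E$. The restriction is stable exactly off the secant variety of the elliptic quintic $E\subset\PP^4$.

Put $N=|E(\FF_q)|$. There are $(q+1)N$ rational secants, and they are disjoint away from $E$. So the secant variety has $N+(q+1)^2N-N^2$ points. The open leaf therefore has
\[ q^4+q^2(\sigma+\bar\sigma)+(\sigma+\bar\sigma)^2-q^2-q=q^2\big(h_2(q_1^{-1},q_2^{-1},q_3^{-1})-1\big) \]
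points, as triality requires. At $(t,t^{-1},1)$ the bracket equals $t^{-2}+t^{-1}+1+t+t^2$, as Corollary~\ref{cor:main}(3) requires.

\end{document}
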